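# Stable motions at iterated random times: Non-Bernoulli noises, Poisson suspensions, and the Hurst exponent as an isomorphism invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary Gaussian sequence with trivial tail is a moving average of independent variables. We show that for symmetric $\alpha$-stable sequences, $0<\alpha<2$, even the nonlinear form of this statement fails. The increments of the indicator fractional stable motion whose random time is iterated Brownian motion have trivial tail, but they are not a stationary function of any i.i.d. sequence.

This process belongs to a family indexed by $\alpha$ and the Hurst exponent $H\in(0,1/(2\alpha))$. Using entropy along thin sets of times, we define an isomorphism invariant and show that it equals $\alpha H$. Two increment flows in the family are isomorphic if and only if they have the same value of $\alpha H$.

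As a consequence, there is a continuum of nonisomorphic Poisson suspensions which are Kolmogorov but not Bernoulli. When $1\le\alpha<2$, there is also a continuum of such fractional stable noises for each Hurst exponent in $(0,1)$.

## 1. Introduction

Let $Y$ be an $H'$-self-similar process with stationary increments ($H'$-sssi) and finite mean, defined on $(\Omega',\mathbf P')$. Let $M$ be a symmetric $\alpha$-stable (S$\alpha$S) random measure with control measure $\mathbf P'\times\text{Lebesgue}$. The *indicator fractional stable motion* with random time $Y$ is
$$\Gamma_t=\int_{\Omega'\times\mathbb R}1_{[0,Y_t(\omega')]}(x)\,M(d\omega',dx).\tag{1}$$
It is $H$-sssi with $H=H'/\alpha$. We call the stationary sequence $X_n=\Gamma_n-\Gamma_{n-1}$ its *noise*.

These processes were introduced by Jung [11]. Jung and Markowsky [12] obtained them as limits of sums of independent random walks at random times, just as Cohen and Samorodnitsky [5] had obtained local time fractional stable motions from random walks in random scenery. They also showed that such constructions can be iterated. For instance, $Y$ may be Burdzy's iterated Brownian motion [4].

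When $\alpha=2$, all of these processes are fractional Brownian motions, and their noises are moving averages. The interest of the case $\alpha<2$ is that the processes are new. So far this has been expressed through the flow which Rosiński [21] attached to a stationary stable process. Mixed moving averages have dissipative flows, while the processes of [5, 11] have null conservative flows in the sense of Samorodnitsky [24].

This distinction is a linear one. It leaves open whether the noise is a *factor of i.i.d.*, that is, whether
$$X_n=F\big((\varepsilon_{n+k})_{k\in\mathbb Z}\big)$$
in law, for some measurable $F$ and some i.i.d. sequence $(\varepsilon_k)$.

Conservativity alone does not prevent this. A stationary stable process is a factor of a gas of independent particles, or *Poisson suspension* (see Roy [22]), and the classical gases are Bernoulli, meaning isomorphic to i.i.d. sequences. This holds for the ideal gas, and Kalikow [13] and Grabinsky [9] proved it for independent recurrent random walks and countable Markov chains. For general gases there are criteria for mixing and for the Kolmogorov property [8, 22], and there is a theory of entropy [10]. Kolmogorov systems which are not Bernoulli have been known since the work of Ornstein and Shields [18, 19]. However, we know of no earlier example among Poisson suspensions or among stable processes.

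We show that (1), with iterated Brownian motion as its random time, is such an example for every $\alpha<2$. We place it in a two-parameter family and classify the increment flows of the family up to isomorphism. The complete invariant is $\alpha H$. Thus, for fixed $\alpha$, the Hurst exponent survives every invertible stationary recoding. By contrast, all fractional Gaussian noises are isomorphic.

The closest earlier result is Kalikow's theorem [14] that a single random walk in random scenery is not Bernoulli; see also Rudolph [23] and den Hollander and Steif [6]. From this line of work we take the idea of watching a walk along a Cantor set of times, which is explicit in Austin [2]. We combine it with entropy along a subsequence, a notion due to Kushnirenko [15].

Here is the mechanism. Watch a random walk in a scenery with $q$ colors at the times of a discrete Cantor set of dimension $d<1/2$. The walk is seldom seen twice at one site, so the colors carry entropy of order $\log q$ per point. Once the scenery is known, only the positions are uncertain. They cost a bounded amount of entropy per point, because most gaps of a Cantor set are short. For large $q$, a fixed proportion of the entropy is therefore predictable from the distant past, and this cannot happen in a factor of i.i.d.

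In a gas, one must also say which particle is being seen. About $n^{\alpha H}$ particles pass by in $n$ units of time, and we prove that the threshold for this to be cheap is $d=\alpha H$.

To apply this to $\Gamma$, we must recover the particles and their sceneries from the sum. This is in the spirit of Burdzy's recovery of two Brownian motions from their composition [4], and of scenery reconstruction [17].

Section 2 defines the processes and the invariant, and ends with the main results. Section 3 extracts the sceneries from $\Gamma$. Section 4 computes the invariant, and Section 5 treats arbitrary Hurst exponents.

## 2. Stable motions and gases of particles

Throughout, $\alpha\in(0,2)$, $\rho\in(0,1)$ and
$$w=\frac{1-\rho}{2},\qquad H=\frac w\alpha .$$
The constants $c,C$ may change from line to line. We use the Mecke formula and the marking theorem for Poisson processes as given in [16].

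### 2.1. Regenerative sceneries

A *scenery* is a function $\phi:\mathbb R\to\{-1,0,1\}$ whose zero set $Z$ is closed and Lebesgue-null, and which is constant on each component of $\mathbb R\setminus Z$. We call these components *gaps*, and the value of $\phi$ on a gap its *color*. Put $\theta_y\phi=\phi(y+\cdot)$.

Take a Poisson process of pairs $(v,\ell)\in\mathbb R\times(0,\infty)$ with intensity $dv\,\ell^{-1-\rho}d\ell$, and add one more pair $(0,\ell_0)$. Lay down gaps of lengths $\ell$ in the order of $v$, so that they cover almost all of the line, and color them by independent fair signs. Put the origin in the added gap, at distance $x$ from its left end. Let $m$ be the $\sigma$-finite law of this scenery when $(\ell_0,x)$ is given the measure
$$\ell_0^{-1-\rho}\,1_{\{0<x<\ell_0\}}\,d\ell_0\,dx .$$

On either side of the central gap, $Z$ is the closed range of a $\rho$-stable subordinator. Almost everywhere, the gaps have distinct lengths, no two share an endpoint, and gaps of both colors accumulate at every endpoint.

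The measure $m$ is translation invariant; compare [7]. Indeed, by the Mecke formula, choosing $(\phi,y)$ from $m(d\phi)\,dy$ amounts to marking two points in one or two added gaps, in a way that is symmetric in the two points. So $m(d\phi)\,dy$ is invariant under $(\phi,y)\mapsto(\theta_y\phi,-y)$. Hence the $y$ for which $\theta_y$ preserves $m$ form a conull subgroup of $\mathbb R$, which must be $\mathbb R$.

The image of $m$ under $\phi\mapsto\phi(a\,\cdot)$ is $a^{1-\rho}m$. We also have
$$m(Z\cap[0,R]\ne\varnothing)=cR^{1-\rho},\tag{2}$$
$$m\big(Z\text{ meets both }[-R,R]\text{ and }[y-R,y+R]\big)\le C_R(1+|y|)^{\rho-1}.\tag{3}$$
For (3), restart the subordinator at the first zero in the left interval. Then use that its overshoot over a level, divided by that level, has density $cz^{-\rho}(1+z)^{-1}$ [3, Chapter III].

### 2.2. Particles and the stable motion

Let $E_0$ be the space of pairs $(\phi,W)$, where $W$ is a two-sided Brownian path with $W_0=0$. Give it the measure $\mu_0=m\times\text{Wiener}$. This measure is preserved by the flow
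$$T_t(\phi,W)=(\theta_{W_t}\phi,\;W_{t+\cdot}-W_t).$$

A *particle* is a point $(u,\phi,W)$ of $E=(0,\infty)\times E_0$. Its *amplitude* is $u$, and its *record* is the path $\chi_t=\phi(W_t)$. The flow leaves $u$ fixed. The *gas* $\Pi$ is the Poisson process on $E$ with intensity
$$\mu=\alpha u^{-1-\alpha}du\times\mu_0 .$$
We also write $T_t$ for the probability-preserving flow which moves all particles of the gas at once. Define
$$\Gamma_t=\Gamma^{\alpha,H}_t=\sum_j u_j\,\frac{\chi^j_t-\chi^j_0}{2},\qquad t\in\mathbb R,\tag{4}$$
where the sum is the limit, as $k\to\infty$, of the sums over the particles with $u_j>2^{-k}$.

A particle *touches* a set of times $U$ if $W_t\in Z$ for some $t\in U$. Its record is constant on any interval that it does not touch. By (2) and Brownian scaling, a compact interval $U$ satisfies
$$\mu_0(\text{touches }U)=c|U|^w.\tag{5}$$

**Lemma 2.1.** *Almost surely, the series (4) converges uniformly on bounded intervals, and no time is touched by more than $1/w$ particles.*

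*Proof.* It suffices to work on $[0,1]$. Only finitely many particles with $u>1$ touch this interval. Let $S_k$ be the part of (4) with $2^{-k-1}<u\le2^{-k}$, and let $N_k$ be the number of these particles touching $[0,1]$. By Markov's inequality and Borel–Cantelli, $N_k\le k^22^{\alpha k}$ for large $k$.

Choose an integer $q$ with $qw\ge\alpha+1$, and cut $[0,1]$ into $2^{qk}$ equal cells. By (5), the probability that some cell is touched by more than $q$ of these particles is at most $2^{qk}(C2^{-k})^{q+1}$.

Since $m$ is invariant under $\phi\mapsto-\phi$, Hoeffding's inequality gives
$$\mathbf P\big(|S_k(t)|>k2^{-k}\sqrt{N_k}\big)\le2e^{-k^2/2}$$
at each endpoint $t$ of a cell. By Borel–Cantelli, $\sup_{[0,1]}|S_k|\le2^{-k}(k^22^{\alpha k/2}+q)$ for large $k$. This bound is summable.

Now let $p>1/w$ be an integer, and cut $[0,1]$ into $N$ equal cells. The probability that some cell is touched by $p$ particles with $u>\varepsilon$ is at most $N(C_\varepsilon N^{-w})^p$, which tends to zero. $\square$

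By the exponential formula for Poisson processes, $\Gamma$ is a constant multiple, in law, of
$$\int_{E_0}\frac{\chi_t-\chi_0}{2}\,dM,$$
where $M$ is S$\alpha$S with control measure $\mu_0$. The invariance and scaling of $m$ show that $\Gamma$ is $H$-sssi. Its *increment flow* is the flow $\Gamma\mapsto\Gamma_{t+\cdot}-\Gamma_t$, which is a factor of the gas.

**Remark.** Let $\rho=1/2$, and let $B$ be a two-sided Brownian motion. By excursion theory, $m$ is a constant multiple of the law of $\operatorname{sgn}(B-x)$ under $dx\times\text{Wiener}$. With $Y_t=B(W_t)$,
$$\frac{\chi_t-\chi_0}{2}=\operatorname{sgn}(x)\,1_{[0,Y_t]}(x).$$
The factor $\operatorname{sgn}(x)$ does not affect a symmetric stable integral. So, up to a constant, $\Gamma^{\alpha,1/(4\alpha)}$ is the process (1) with iterated Brownian motion as its random time.

### 2.3. An isomorphism invariant

Let $T$ be an invertible probability-preserving map. An *observable* is a random variable $\xi$ with finitely many values. Put $\xi_k=\xi\circ T^k$ and $\xi_K=(\xi_k)_{k\in K}$. We write $\operatorname{Ent}$ for Shannon entropy and $\mathrm I$ for mutual information.

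For a nonempty set $K\subset\{0,\dots,L\}$, define
$$\Delta(\xi;K,L)=\frac{\mathrm I(\xi_K\,;\,\xi_{K-2L},\xi_{K-4L},\dots)}{|K|}
=\frac{\operatorname{Ent}(\xi_K)-h(\xi;K,L)}{|K|},\tag{6}$$
where
$$h(\xi;K,L)=\lim_{N\to\infty}\frac1N\operatorname{Ent}\big(\xi_{K+2L\{0,\dots,N-1\}}\big).$$

**Definition 2.2.** A sequence of such pairs $(K_n,L_n)$ is *$d$-thin* if $L_n\to\infty$ and, for some $C$,
$$|K_n\cap[x,x+R]|\le CR^d\qquad\text{for all }n,\ x\text{ and }R\ge1.$$
The *recall dimension* $\mathfrak d(T)$ is the infimum of the $d\in[0,1]$ such that
$$\limsup_n\Delta(\xi;K_n,L_n)>0$$
for some observable $\xi$ and some $d$-thin sequence. If there is no such $d$, then $\mathfrak d(T)=\infty$.

This is an isomorphism invariant. For a stationary sequence $X$, we write $\mathfrak d(X)$ for the recall dimension of its shift.

**Lemma 2.3.**

(a) *In Definition 2.2 it suffices to use observables measurable with respect to an algebra that generates the $\sigma$-field.*

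(b) *Every factor $S$ of $T$ satisfies $\mathfrak d(S)\ge\mathfrak d(T)$.*

(c) *A factor of i.i.d. has recall dimension $\infty$.*

(d) *The noise of an sssi process with positive index has the same recall dimension as the time-one map of its increment flow.*

*Proof.* By the second expression in (6) and subadditivity of entropy,
$$|\Delta(\xi;K,L)-\Delta(\eta;K,L)|\le\operatorname{Ent}(\xi\mid\eta)+\operatorname{Ent}(\eta\mid\xi),$$
uniformly in $K$ and $L$. Together with Fano's inequality, this gives (a). Part (b) holds because a factor has fewer observables. If $\xi$ depends on finitely many coordinates of an i.i.d. sequence, then $\Delta(\xi;K,L)=0$ for large $L$. This gives (c).

For (d), let $\mathcal A_k$ be generated by the values of the process on $2^{-k}\mathbb Z$. These $\sigma$-fields are invariant under the time-one map $T$. By continuity in probability they increase to the whole $\sigma$-field, so (a) gives $\mathfrak d(T)=\inf_k\mathfrak d(T|_{\mathcal A_k})$.

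Let $S=T|_{\mathcal A_0}$, which is the shift of the noise. By self-similarity, $T|_{\mathcal A_k}$ is isomorphic to $S^{2^k}$. Replacing $(K_n,L_n)$ by $(2^kK_n,2^kL_n)$ shows that $\mathfrak d(S^{2^k})\ge\mathfrak d(S)$. The infimum is therefore attained at $k=0$. $\square$

### 2.4. Main results

A system is *Kolmogorov* if it has a sub-$\sigma$-field whose translates increase to the whole $\sigma$-field and decrease to the trivial one. This property passes to factors [20].

**Theorem 2.4.** *Let $\alpha\in(0,2)$ and $H\in(0,1/(2\alpha))$, and let $X^{\alpha,H}$ be the noise of $\Gamma^{\alpha,H}$.*

(i) *The tail $\bigcap_n\sigma(X^{\alpha,H}_k:k\le-n)$ is trivial. In particular, the noise is Kolmogorov.*

(ii) *We have*
$$\mathfrak d(X^{\alpha,H})=\alpha H.$$
*Consequently, $X^{\alpha,H}$ is not a factor of i.i.d., and it is not a factor of $X^{\alpha_1,H_1}$ if $\alpha_1H_1>\alpha H$.*

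(iii) *The increment flows of $\Gamma^{\alpha,H}$ and $\Gamma^{\alpha_1,H_1}$ are isomorphic if and only if $\alpha H=\alpha_1H_1$.*

The Poisson suspension of a $\sigma$-finite measure-preserving system is the induced map on the Poisson process having that measure as its intensity.

**Corollary 2.5.** *For each $\rho\in(0,1)$, the system $(E_0,\mu_0,T_1)$ is conservative and ergodic. Its Poisson suspension is Kolmogorov and has recall dimension $(1-\rho)/2$. These suspensions are not Bernoulli, and no two of them are isomorphic.*

## 3. Sceneries extracted from the stable motion

In this section, paths which agree Lebesgue-almost everywhere are identified. By continuity in probability, the class of $\Gamma$ is measurable with respect to $\mathcal A_\Gamma=\sigma(\Gamma_t:t\in\mathbb R)$, modulo null sets.

We say that $F$ *determines* $G$ if, outside a null set, equal values of $F$ force equal values of $G$. For Borel maps between standard Borel spaces, this implies that $G$ is almost everywhere a measurable function of $F$.

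A particle is *active* at time $\tau$ if its record is not almost everywhere constant in any neighborhood of $\tau$. Its active times form a closed subset of the null set $\{t:W_t\in Z\}$. We call the complementary intervals its *rests*. The rests are bounded, by recurrence of $W$, and their endpoints are dense in the set of active times.

**Proposition 3.1.** *Modulo null sets, $\mathcal A_\Gamma$ is the $\sigma$-field generated by the point process $\{(u_j,\chi^j)\}$ of amplitudes and records.*

*Proof.* A fixed time is almost surely touched by no particle. So (4) expresses each $\Gamma_t$ as a function of this point process. We must prove the converse.

By the same observation and the Mecke formula, almost surely,
$$\text{no particle is active at an endpoint of a rest of another particle.}\tag{7}$$
Also, the amplitudes are almost surely linearly independent over $\mathbb Q$.

For $\tau\in\mathbb R$, let $\operatorname{Cl}(\tau)$ be the intersection of the essential ranges of $\Gamma$ over all neighborhoods of $\tau$. Let $J$ be the set of particles active at $\tau$. By Lemma 2.1, $J$ is finite, and $\Gamma-\frac12\sum_{j\in J}u_j\chi^j$ has an essential limit $z$ at $\tau$. Hence
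$$\operatorname{Cl}(\tau)=\Big\{z+\frac12\sum_{j\in J}u_js_j:s\in\Sigma\Big\},$$
where $\Sigma\subset\{-1,1\}^J$ is the set of patterns that $(\chi^j)_{j\in J}$ takes with positive measure in every neighborhood of $\tau$. Distinct patterns give distinct values, and each coordinate takes both signs in $\Sigma$.

If $J$ is empty, then $\operatorname{Cl}(\tau)$ is one point. If $J=\{j\}$, it consists of two points at distance $u_j$.

If $|J|\ge2$, it has at least three points. Otherwise $\Sigma=\{s,-s\}$, so two active particles would have the same record near $\tau$, up to sign. They would then have the same active times near $\tau$, contrary to (7).

It follows that the amplitudes are exactly the diameters of the two-point sets $\operatorname{Cl}(\tau)$. By (7), the active set of particle $j$ is the closure of the set of $\tau$ for which $\operatorname{Cl}(\tau)$ consists of two points at distance $u_j$.

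Finally, let $\tau$ be the right endpoint of a rest of particle $j$. The record equals $+1$ on this rest if and only if the essential left limit of $\Gamma$ at $\tau$ is the larger point of $\operatorname{Cl}(\tau)$. Thus $\Gamma$ determines every record. $\square$

**Proposition 3.2.** *For $\mu_0$-almost every $(\phi,W)$, the record determines the scenery together with the gap containing the origin, up to translation and reflection.*

*Proof.* For $t\ge0$, let $\tau(t)=\inf\{s\ge t:W_s\in Z\}$. For rational $s$, the point $W_{\tau(s)}$ is an endpoint of the gap containing $W_s$. Immediately after $\tau(s)$, the path $W$ crosses this endpoint and visits gaps of both colors. So $\tau(s)$ is the first active time after $s$, and the record determines it.

*Recognizing an endpoint.* Let $s<s'$ be rational with $\tau(s)<s'$. We claim that, for a constant $\kappa>1/4$,
$$\lim_{n\to\infty}\frac1n\sum_{j=1}^n\chi_{\tau(s)+4^{-j}}\,\chi_{\tau(s')+4^{-j}}
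=\begin{cases}\kappa,&W_{\tau(s)}=W_{\tau(s')},\\[2pt] \pm1/4,&\text{otherwise.}\end{cases}\tag{8}$$
Almost surely the record is locally constant at all the times appearing here, so the left side is determined by its class.

Let $\psi$ equal $1$ on $(-\infty,0)$. On $(0,\infty)$, let $\psi$ be the scenery given by the closed range of a $\rho$-stable subordinator started at $0$, with independent fair colors. Its law is invariant under dilations. Take an independent copy $\psi'$ and independent Brownian motions $B,B'$. The two sequences
$$\psi(B_{4^{-j}})\,\psi(B'_{4^{-j}}),\qquad \psi(B_{4^{-j}})\,\psi'(B'_{4^{-j}})$$
are stationary in $j$. Their averages converge by Birkhoff's theorem, and the limits are constant by Blumenthal's zero-one law.

Put $\zeta=\mathbf E[\psi(B_1)\mid\psi]$. This variable has mean $1/2$ and is not constant. So the two limits are $\kappa=\mathbf E\zeta^2>1/4$ and $(\mathbf E\zeta)^2=1/4$.

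These almost sure statements involve only germs at $0$. By the Mecke formula, they apply to the germs of $\phi$ at any one endpoint, and at any two distinct endpoints, after reflecting and multiplying by the color of the gap. This is because distinct endpoints correspond to disjoint one-sided neighborhoods in the variable $v$ of Section 2.1. For almost every $\phi$, they therefore hold simultaneously for its countably many pairs of endpoints.

Now fix such a $\phi$. The increments of $W$ after $\tau(s)$ form a Brownian motion whose germ, on the event $\tau(s)<s'$, is known by time $s'$. The increments after $\tau(s')$ form a Brownian motion independent of the path up to that time. This proves (8).

*Measuring a gap.* Fix a rational $s\ge0$. Let $G$ be the gap containing $W_s$, and put $a=W_{\tau(s)}$. By (8), the record determines, up to a null set,
$$\mathcal N=\{t\ge0:W_t\notin Z,\ W_{\tau(t)}=a\}.$$
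Since $a$ is an endpoint of only one gap, $\mathcal N$ is the set of times at which $W$ lies in $G$ and will next leave it through $a$.

Write $\sigma$ for the exit time from $G$. The ratio ergodic theorem for Brownian motion gives
$$\lim_{R\to\infty}\frac{\int_0^R1_{\mathcal N}(t)\,(\tau(t)-t)\,dt}{\int_0^R1_{\mathcal N}(t)\,dt}
=\frac{\int_G\mathbf E_x[\sigma;W_\sigma=a]\,dx}{\int_G\mathbf P_x(W_\sigma=a)\,dx}
=\frac{|G|^2}{6}.$$
So the record determines the length, as well as the color, of the gap occupied at each rational time.

*Ordering the gaps.* Every gap is visited, and a gap is identified by its length. By continuity of $W$, a gap lies between $G$ and $G'$ if and only if it is visited between every visit to $G$ and every visit to $G'$. This gives the order of the gaps up to reversal. Since $Z$ is null, the distances are sums of lengths of gaps. $\square$

## 4. Proof of Theorem 2.4

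For a $\sigma$-field $\mathcal G$ on $E$, let $\mathcal G^*=\sigma(\Pi(G):G\in\mathcal G)$. We begin with a form of Poisson approximation.

**Lemma 4.1.** *Let $\mathcal G$ be countably generated, with $\mu$ $\sigma$-finite on $\mathcal G$. Let $B_1,\dots,B_p$ be disjoint sets whose union $B$ has finite measure, and put $\delta=\|\mu(B\mid\mathcal G)\|_{L^2(\mu)}$. If $\eta$ is a function of the counts $\Pi(B_1),\dots,\Pi(B_p)$ with at most $q$ values, then*
$$\mathrm I(\eta;\mathcal G^*)\le\omega_{p,q}(\delta),$$
*where $\omega_{p,q}$ is a nondecreasing function, depending only on $p$ and $q$, which tends to $0$ at $0$.*

*Proof.* Put $g_l=\mu(B_l\mid\mathcal G)$ and $g=\sum_lg_l$. By the marking theorem, given $\mathcal G^*$, the particles $e_j$ fall independently into the sets $B_l$ with probabilities $g_l(e_j)$.

By Le Cam's coupling, the conditional law of the counts is within $\sum_jg(e_j)^2$, in total variation, of the law of independent Poisson variables with means $\Lambda_l=\sum_jg_l(e_j)$. We have
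$$\mathbf E\sum_jg(e_j)^2=\delta^2,\qquad\mathbf E\Lambda_l=\mu(B_l),\qquad\operatorname{Var}\Lambda_l\le\delta^2.$$
So the expected total variation distance between the conditional and unconditional laws of $\eta$ is at most $\delta^2+p\delta$. The lemma follows from the uniform continuity of entropy on the laws with $q$ atoms. $\square$

Let $\mathcal F_0=\sigma(u,\phi,W_s:s\le0)$ and $\mathcal F_t=T_t^{-1}\mathcal F_0$. These $\sigma$-fields increase to the whole $\sigma$-field of $E$. For $R\ge1$, put
$$A_R=\{u>1/R,\ Z\cap[-R,R]\ne\varnothing\},\qquad A_R^t=T_t^{-1}A_R.$$
The sets $A_R$ have finite measure and exhaust $E$. By (3),
$$\mu(A_R\cap A_R^t)\le C_R\,\mathbf E(1+|W_t|)^{\rho-1}\le C_R|t|^{-w}.\tag{9}$$

The difference of two independent Brownian increments is again Gaussian. Together with the translation invariance of $m$, this gives, for $t,t'>s$,
$$\int\mu(A_R^t\mid\mathcal F_s)\,\mu(A_R^{t'}\mid\mathcal F_s)\,d\mu
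=\mu\big(A_R\cap A_R^{t+t'-2s}\big)\le C_R(t+t'-2s)^{-w}.\tag{10}$$

### Triviality of the tail

This step follows the usual route to the Kolmogorov property of a gas [8, 22]. By (10), $\|\mu(A_R\mid\mathcal F_s)\|_2\to0$ as $s\to-\infty$. By Lemma 4.1, $\bigcap_s\mathcal F_s^*$ is independent of the counts in every finite partition of $A_R$. These counts generate the $\sigma$-field of the gas as $R$ varies, so the intersection is trivial.

Thus the gas is Kolmogorov. Since $X_n$ is $\mathcal F_n^*$-measurable, part (i) follows.

### The lower bound

**Proposition 4.2.** *The time-one map of the gas has recall dimension at least $w$.*

*Proof.* By Lemma 2.3(a), we may take
$$\xi=F(\Pi(B_1),\dots,\Pi(B_p)),$$
where $F$ has finitely many values and $B_1,\dots,B_p\in\mathcal F_R$ form a partition of $A_R$. Let $(K,L)$ run through a $d$-thin sequence with $0<d<w$. We must show that $\Delta(\xi;K,L)\to0$. Constants may now depend on $\xi$ and on the sequence.

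Put $\mathcal F=\mathcal F_{R-L}$. Every $\xi_k$ with $k\le-L$ is $\mathcal F^*$-measurable, so
$$|K|\,\Delta(\xi;K,L)\le\mathrm I(\xi_K;\mathcal F^*).$$

Fix $Q\ge1$. Cut $K$ wherever two consecutive points are at distance at least $Q$, and call the resulting clusters $K_1<K_2<\cdots$. A cluster with $n$ points has diameter at most $nQ$, so thinness gives $n\le C(nQ)^d$. Hence the clusters have size at most a constant $n_Q$.

Let $\mathcal G_i$ be generated by $\mathcal F$ and the sets $T_k^{-1}B_l$ with $k\in K_1\cup\dots\cup K_{i-1}$. By the chain rule,
$$\mathrm I(\xi_K;\mathcal F^*)\le\sum_i\mathrm I(\xi_{K_i};\mathcal G_i^*).\tag{11}$$

Let $U_i=\bigcup_{k\in K_i}A_R^k$ be the set of particles seen during $K_i$, and let $V_i=U_1\cup\dots\cup U_{i-1}$. For $k\in K_i$, let $\xi_k'$ be the value of $\xi_k$ after the particles in $V_i$ are deleted. By (9) and thinness,
$$\mathbf P(\xi_k\ne\xi'_k)\le\mu(A_R^k\cap V_i)\le C\sum_{k'\in K,\ k'\le k-Q}(k-k')^{-w}\le CQ^{d-w}.$$
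Fano's inequality now gives
$$\mathrm I(\xi_{K_i};\mathcal G_i^*)\le\varepsilon(Q)\,|K_i|+\mathrm I(\xi'_{K_i};\mathcal G_i^*),\tag{12}$$
where $\varepsilon(Q)\to0$ as $Q\to\infty$.

The variable $\xi'_{K_i}$ is a function of the counts in a partition of $B=U_i\setminus V_i$ into at most $(p+1)^{n_Q}$ sets. Put $f=\mu(U_i\mid\mathcal F)$ and $v=\mu(V_i\mid\mathcal F)$. The set $V_i$ belongs to $\mathcal G_i$, and the traces of $\mathcal G_i$ and $\mathcal F$ on its complement agree. Hence, with $0/0=0$,
$$\mu(B\mid\mathcal G_i)=1_{V_i^c}\,\frac{\mu(B\mid\mathcal F)}{1-v}.$$

We have $\mu(B\mid\mathcal F)\le\min(f,1-v)$. Treating the cases $v\le1/2$ and $v>1/2$ separately, and then using (10), we obtain
$$\|\mu(B\mid\mathcal G_i)\|_2^2=\int\frac{\mu(B\mid\mathcal F)^2}{1-v}\,d\mu
\le2\int f(f+v)\,d\mu\le Cn_Q|K|(L-R)^{-w}.$$
This tends to zero because $|K|\le CL^d$.

By Lemma 4.1, the last term of (12) tends to zero uniformly in $i$. There are at most $|K|$ clusters, so (11) gives $\limsup\Delta(\xi;K,L)\le\varepsilon(Q)$. Let $Q\to\infty$. $\square$

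### The upper bound

Call a gap a *unit gap* if its length lies in $[1,2)$. For a unit gap $G$, consider the gaps of length less than $1$ which are strictly closer to $G$ than to any other unit gap. There are infinitely many, and they lie in a bounded set. The *$r$-signature* of $G$ is the list of colors of the $r$ longest of them, in order of decreasing length.

Different unit gaps use disjoint families of gaps. So, given $Z$, the signatures are independent and uniform on $\{-1,1\}^r$.

Let
$$A=\{u>1,\ \text{the origin lies in a unit gap}\},\qquad a=\mu(A)\in(0,\infty).$$
If exactly one particle lies in $A$, let $\xi^{(r)}$ be the $r$-signature of the gap that it occupies. Otherwise let $\xi^{(r)}=*$. By Propositions 3.1 and 3.2, this observable is $\mathcal A_\Gamma$-measurable.

**Proposition 4.3.** *For each $d\in(w,1/2)$, there are an integer $r$ and a $d$-thin sequence along which $\Delta(\xi^{(r)};K,L)\ge1$.*

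*Proof.* Write $\xi=\xi^{(r)}$. Put $b=2^{1/d}$, so that $b>4$ and $b^w<2$. For a constant $D\ge6$, let $n_j=\lceil Db^j\rceil$. Then $n_0+\dots+n_{j-1}\le n_j/2$. Set
$$K=K_J=\Big\{\sum_{j<J}\epsilon_jn_j:\epsilon_j\in\{0,1\}\Big\},\qquad L=n_J.$$

Given $k\in K$, there are $2^j$ points of $K$ whose highest digit differing from that of $k$ is digit $j$. Each is at distance at least $n_j/2$ from $k$. It follows that the sequence is $d$-thin and that
$$\sum_{k'\in K,\ k'\ne k}|k-k'|^{-1/2}\le CD^{-1/2}.\tag{13}$$

A *site* is a pair consisting of a particle with $u>1$ and one of its unit gaps. When $\xi_k\ne*$, we say that the corresponding site is *displayed* at time $k$.

*Entropy of one block.* A site is displayed at a given time with probability $ae^{-a}$. The expected number of sites occupied at both times $k$ and $k'$ is at most
$$a\,\mathbf P(|W_{k-k'}|\le2)\le2a|k-k'|^{-1/2}.$$
By (13), we can fix $D$ so that the expected number of distinct sites displayed during $K$ is at least $\frac12ae^{-a}|K|$. Conditioning on everything except the colors gives
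$$\operatorname{Ent}(\xi_K)\ge\tfrac12ae^{-a}\,(r\log2)\,|K|.\tag{14}$$

*Naming the sites.* For a compact interval of times $U$, possibly a single point, let $V(U)$ be the number of sites visited during $U$. Let $N(U)$ be the number of particles which own these sites. The variable $N(U)$ is Poisson. If $|U|\le n$ with $n\ge2$, then
$$\mathbf EN(U)\le Cn^w,\qquad\mathbf EV(U)\le Cn^{1/2}.\tag{15}$$
Indeed, a visited unit gap lies in the $2$-neighborhood of the interval $W(U)$, so the first bound follows from (2). For the second, bound the number of these gaps by the length that they cover in this neighborhood, and use the translation invariance of $m$.

Give each site visited during $U$ a *$U$-name* $(i,l)$. Here $i$ is the rank of its particle, by amplitude, among these $N(U)$ particles. The number $l$ is the rank of its gap, from the left, among the unit gaps which that particle visits during $U$. Because $W$ is continuous, these are consecutive unit gaps of its scenery.

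For an interval $U'\subset U$, the *dictionary* from $U'$ to $U$ lists the $U$-names of the sites with $U'$-names $(1,1),\dots,(N(U'),1)$. It translates every name: if $(i',1)$ becomes $(i,l)$, then $(i',l')$ becomes $(i,l+l'-1)$.

The dictionary has at most $N(U)$ entries, each a pair of integers bounded by $V(U)$. Encode each integer $z$, including the length of the list, by a prefix code of length $O(\log(e+z))$. Entropy is at most expected code length, so
$$\operatorname{Ent}(\text{dictionary})\le C\,\mathbf E\big[(1+N(U))\log(e+V(U))\big]\le Cn^w\log n.\tag{16}$$
The last step uses Cauchy–Schwarz, the concavity of $\log^2(e+z)$, and (15).

*Entropy of many blocks.* Let $F=K+2L\{0,\dots,2^p-1\}$. Put $n_j'=n_j$ for $j<J$, and $n'_{J+i}=2^{i+1}L$ for $i\ge0$. Then
$$F=\Big\{\sum_{j<J+p}\epsilon_jn'_j:\epsilon_j\in\{0,1\}\Big\},\qquad n'_j\le4Db^j.$$

Fixing the digits of index at least $j$ and taking convex hulls gives $2^{-j}|F|$ intervals of level $j$, each of length at most $n'_j$. These intervals form a binary tree whose leaves are the points of $F$. By (16), the dictionaries from all intervals to their parents have total entropy at most
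$$C|F|\sum_{j\ge1}2^{-j}(4Db^j)^w\log(4Db^j)=C_1|F|.$$
The series converges because $b^w<2$. The constant $C_1$ does not depend on $J$, $p$ or $r$.

The dictionary at a leaf $k$ tells us whether a site is displayed at time $k$. Composing dictionaries gives the name of that site in the root interval. So $\xi_F$ is determined by the dictionaries and the list of signatures of all sites visited during the root interval. By (15), this list has entropy at most $Cr(2^pL)^{1/2}$. Therefore
$$\operatorname{Ent}(\xi_F)\le C_12^p|K|+Cr(2^pL)^{1/2}.$$

Divide by $2^p$ and let $p\to\infty$, to get $h(\xi;K,L)\le C_1|K|$. With (14), this yields
$$\Delta(\xi;K,L)\ge\tfrac12ae^{-a}\,r\log2-C_1$$
for every $J$. Choose $r$ large. $\square$

### Conclusion

*Proof of Theorem 2.4(ii) and (iii).* The time-one map of the increment flow is the restriction of $T_1$ to $\mathcal A_\Gamma$. Its recall dimension is at least $w$ by Proposition 4.2 and Lemma 2.3(b), and at most $w$ by Proposition 4.3. By Lemma 2.3(d), $\mathfrak d(X^{\alpha,H})=w=\alpha H$. The remaining assertions of (ii) follow from Lemma 2.3(b) and (c).

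Isomorphic flows have isomorphic time-one maps, so they have the same value of $\alpha H$.

Conversely, Proposition 3.1 identifies the increment flow with the shift of the Poisson process of amplitudes and records. The map $u\mapsto u^{-\alpha}$ turns the intensity of the amplitudes into Lebesgue measure on $(0,\infty)$. The resulting flow depends only on $\rho=1-2\alpha H$. $\square$

*Proof of Corollary 2.5.* Keep the particles with $u>1$ and forget their amplitudes. This realizes the suspension of $(E_0,\mu_0,T_1)$ as a factor of the gas, so it is Kolmogorov. Every $\xi^{(r)}$ is measurable with respect to this factor. Propositions 4.2 and 4.3 therefore show that its recall dimension is $w$.

The set $\{Z\cap[-1,1]\ne\varnothing\}$ has finite measure, and almost every orbit visits it infinitely often, by recurrence of $(W_n)$. Hence the base is conservative [1, Chapter 1].

For ergodicity, apply Hopf's ratio ergodic theorem, relative to this set, to an integrable function of $\phi$ and $W|_{[-n,n]}$. The forward and backward limits coincide. The first depends only on $(\phi,W|_{[0,\infty)})$ and the second only on $(\phi,W|_{(-\infty,0]})$, so both depend only on $\phi$.

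By density, every invariant set depends only on $\phi$, and it is then invariant under the translations $\theta_y$. Cutting the scenery at the left ends of its unit gaps represents the translation flow as a special flow over an i.i.d. sequence. Such a flow is ergodic. $\square$

## 5. A construction for every Hurst exponent

Fractional integration changes the Hurst exponent without changing the increment flow. This spreads the examples over the whole range $0<H<1$.

**Theorem 5.1.** *Let $1\le\alpha<2$, $0<H<1$ and $0<w<1/2$ be arbitrary. There is an $H$-sssi S$\alpha$S process whose noise is Kolmogorov and has recall dimension $w$.*

*In particular, for each such $\alpha$ and $H$ there is a continuum of nonisomorphic Kolmogorov fractional stable noises, none of which is a factor of i.i.d.*

*Proof.* Put $H_0=w/\alpha$ and $\Gamma=\Gamma^{\alpha,H_0}$. Let $\mathbb B$ be the closure in probability of the linear span of the variables $\Gamma_t$. It consists of jointly S$\alpha$S variables. Since $\alpha\ge1$, it is a Banach space when normed by the scale parameter [25], and $\|\Gamma_t-\Gamma_s\|=c|t-s|^{H_0}$. All integrals of processes below are taken in $\mathbb B$.

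We use Calderón's reproducing formula. Choose an even Schwartz function $\psi$ whose Fourier transform is nonnegative, is compactly supported away from $0$, and satisfies $\int_0^\infty\widehat\psi(a)\,da/a=1$. Put $\psi_a=a^{-1}\psi(\cdot/a)$ and
$$G_a(t)=(\Gamma*\psi_a)(t)-(\Gamma*\psi_a)(0).$$
Since $\psi$ and $\psi'$ have integral zero, $\|G_a(t)\|\le Ca^{H_0}\min(1,|t|/a)$. So we may define
$$\widetilde\Gamma_t=\int_0^\infty a^{H-H_0}\,G_a(t)\,\frac{da}{a}.$$

Replacing $\Gamma$ by $\Gamma_{s+\cdot}-\Gamma_s$ replaces $\widetilde\Gamma$ by $\widetilde\Gamma_{s+\cdot}-\widetilde\Gamma_s$. Replacing $\Gamma$ by $c^{-H_0}\Gamma_{c\,\cdot}$ replaces $\widetilde\Gamma$ by $c^{-H}\widetilde\Gamma_{c\,\cdot}$. Thus $\widetilde\Gamma$ is an $H$-sssi S$\alpha$S process, and its increment flow is a factor of that of $\Gamma$.

We now invert the construction. Let $g$ be a Schwartz function with $\widehat g$ compactly supported away from $0$. By Fubini's theorem,
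$$\widetilde\Gamma*g=\Gamma*g_1,\qquad\text{where}\quad\widehat{g_1}(z)=c\,|z|^{H_0-H}\,\widehat g(z),\quad c>0.$$
We can choose $g$ so that $g_1=\psi_a$. Hence every $G_a(t)$ lies in the closed span of $\widetilde\Gamma$.

Next, $\int_\varepsilon^R\psi_a\,da/a=\varphi_\varepsilon-\varphi_R$, where $\varphi$ is the Schwartz function with $\widehat\varphi(z)=\int_{|z|}^\infty\widehat\psi(a)\,da/a$. This function has integral one. Therefore
$$\Big\|\int_\varepsilon^RG_a(t)\,\frac{da}a-\Gamma_t\Big\|\le C\big(\varepsilon^{H_0}+|t|R^{H_0-1}\big),$$
which tends to zero as $\varepsilon\to0$ and $R\to\infty$.

So $\Gamma$ and $\widetilde\Gamma$ generate the same $\sigma$-field, and their increment flows are isomorphic. The noise of $\widetilde\Gamma$ is Kolmogorov because it is a factor of the gas. By Lemma 2.3(d), its recall dimension is $w$. $\square$

**Remark.** Our argument uses the scenery carried by each particle. It does not decide whether the noise of (1), or of its local time counterpart in [5], is a factor of i.i.d. when the random time is a fractional Brownian motion.

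## References

[1] Aaronson, J. (1997). *An Introduction to Infinite Ergodic Theory*. Amer. Math. Soc., Providence, RI.

[2] Austin, T. (2014). Scenery entropy as an invariant of RWRS processes. Preprint, arXiv:1405.1468.

[3] Bertoin, J. (1996). *Lévy Processes*. Cambridge Univ. Press, Cambridge.

[4] Burdzy, K. (1993). Some path properties of iterated Brownian motion. In *Seminar on Stochastic Processes, 1992* 67–87. Birkhäuser, Boston.

[5] Cohen, S. and Samorodnitsky, G. (2006). Random rewards, fractional Brownian local times and stable self-similar processes. *Ann. Appl. Probab.* **16** 1432–1461.

[6] den Hollander, F. and Steif, J. E. (1997). Mixing properties of the generalized $T,T^{-1}$-process. *J. Anal. Math.* **72** 165–202.

[7] Fitzsimmons, P. J. and Taksar, M. (1988). Stationary regenerative sets and subordinators. *Ann. Probab.* **16** 1299–1305.

[8] Goldstein, S. and Lebowitz, J. L. (1974). Ergodic properties of an infinite system of particles moving independently in a periodic field. *Comm. Math. Phys.* **37** 1–18.

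[9] Grabinsky, G. (1984). Poisson process over $\sigma$-finite Markov chains. *Pacific J. Math.* **111** 301–315.

[10] Janvresse, É., Meyerovitch, T., Roy, E. and de la Rue, T. (2010). Poisson suspensions and entropy for infinite transformations. *Trans. Amer. Math. Soc.* **362** 3069–3094.

[11] Jung, P. (2011). Indicator fractional stable motions. *Electron. Commun. Probab.* **16** 165–173.

[12] Jung, P. and Markowsky, G. (2013). Random walks at random times: Convergence to iterated Lévy motion, fractional stable motions, and other self-similar processes. *Ann. Probab.* **41** 2682–2708.

[13] Kalikow, S. (1981). A Poisson random walk is Bernoulli. *Comm. Math. Phys.* **81** 495–499.

[14] Kalikow, S. (1982). $T,T^{-1}$ transformation is not loosely Bernoulli. *Ann. of Math. (2)* **115** 393–409.

[15] Kushnirenko, A. G. (1967). On metric invariants of entropy type. *Russian Math. Surveys* **22**(5) 53–61.

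[16] Last, G. and Penrose, M. (2017). *Lectures on the Poisson Process*. Cambridge Univ. Press, Cambridge.

[17] Matzinger, H. (1999). Reconstructing a three-color scenery by observing it along a simple random walk path. *Random Structures Algorithms* **15** 196–207.

[18] Ornstein, D. S. (1973). An example of a Kolmogorov automorphism that is not a Bernoulli shift. *Adv. Math.* **10** 49–62.

[19] Ornstein, D. S. and Shields, P. C. (1973). An uncountable family of $K$-automorphisms. *Adv. Math.* **10** 63–88.

[20] Rokhlin, V. A. and Sinai, Ya. G. (1961). Construction and properties of invariant measurable partitions. *Dokl. Akad. Nauk SSSR* **141** 1038–1041.

[21] Rosiński, J. (1995). On the structure of stationary stable processes. *Ann. Probab.* **23** 1163–1187.

[22] Roy, E. (2007). Ergodic properties of Poissonian ID processes. *Ann. Probab.* **35** 551–576.

[23] Rudolph, D. J. (1988). Asymptotically Brownian skew products give non-loosely Bernoulli $K$-automorphisms. *Invent. Math.* **91** 105–128.

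[24] Samorodnitsky, G. (2005). Null flows, positive flows and the structure of stationary symmetric stable processes. *Ann. Probab.* **33** 1782–1803.

[25] Samorodnitsky, G. and Taqqu, M. S. (1994). *Stable Non-Gaussian Random Processes*. Chapman & Hall, New York.
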